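# The local plectic conjecture at every prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the local form of the plectic conjecture of Nekovář and Scholl for Shimura varieties of abelian type, with ℓ-power torsion coefficients and ℓ ≠ p. The prime p may be inert or ramified, the level at p is arbitrary, and the variety need not be compact. The action respects Hecke operators, cup products and restriction to Shimura subvarieties. Each factor of the plectic group satisfies its own Eichler–Shimura relation.

## 1. Introduction

### 1.1. Overview

Suppose that the group of a Shimura datum is a Weil restriction from a totally real field. Nekovář and Scholl [NS, Conjecture 6.1] predict that the Galois action on the cohomology then extends to a much larger group, which acts separately at each embedding of the field and also permutes the embeddings. The prediction has a counterpart at every prime p.

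Daniels, van Hoften, Kim and Zhang [DHKZ, §5.7] use Igusa stacks to prove this counterpart, for Weil groups, when p splits completely. In that case the local plectic group is a direct product and contains no permutations. Here we treat all primes. The additional task is to construct the permutations, coherently on the cohomology complex.

### 1.2. Main results

Let $(\mathsf G,\mathsf X)$ be a Shimura datum of abelian type, of dimension $d$. Fix $\mathbb C\simeq\overline{\mathbb Q}_p$, and let $E$ be the resulting completion of the reflex field. We assume only that
$$G:=\mathsf G_{\mathbb Q_p}=\operatorname{Res}_{F/\mathbb Q_p}H,$$
where $F$ is a finite étale $\mathbb Q_p$-algebra and $H$ is connected reductive over $F$. This holds at every p if $\mathsf G$ is a Weil restriction.

Put $I=\operatorname{Hom}(F,\overline{\mathbb Q}_p)$. The Hodge cocharacter is a tuple $\mu=(\mu_\tau)_{\tau\in I}$, where $\mu_\tau$ is a conjugacy class of minuscule cocharacters of $H\otimes_{F,\tau}\overline{\mathbb Q}_p$. The group
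$$\Gamma^{\rm pl}=\operatorname{Aut}_F(F\otimes_{\mathbb Q_p}\overline{\mathbb Q}_p)$$
acts on such tuples. The stabilizer $\Gamma^{\rm pl}_\mu$ of $\mu$ is the *local plectic reflex Galois group*, and it contains $\operatorname{Gal}_E$. For example, for a Hilbert modular variety with $F$ a field, it is the wreath product $\operatorname{Gal}_F\wr S_d$.

Fix $\ell\ne p$ and a finite ring $\Lambda$ of ℓ-power order, with a chosen $\sqrt p\in\Lambda$. Let $K=K_pK^p$ be a neat level such that $K^p$ is acceptable with respect to $K_p$ in the sense of [DHKZ, §5.3]. For any $K_p$, this holds for a cofinal family of $K^p$. Let $\mathbb W$ be a standard $\Lambda$-local system [DHKZ, §5.2], for example the constant one. Write $S_K$ for the Shimura variety over $\overline{\mathbb Q}_p$.

**Theorem 1.** *The complexes $R\Gamma(S_K,\mathbb W)$ and $R\Gamma_c(S_K,\mathbb W)$, with their actions of $\operatorname{Gal}_E$, lift canonically to the derived category of continuous representations of $\Gamma_\mu^{\rm pl}$. The lifts are compatible with change of level and with Hecke operators.*

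**Theorem 2.** *The action of Theorem 1 has the following properties.*

1. *The cup product $H^i(S_K,\mathbb W)\otimes H^j(S_K,\mathbb W')\to H^{i+j}(S_K,\mathbb W\otimes\mathbb W')$ is $\Gamma^{\rm pl}_\mu$-equivariant.*
2. *Let $(\mathsf G',\mathsf X')\to(\mathsf G,\mathsf X)$ be a morphism of Shimura data of abelian type which, over $\mathbb Q_p$, is the Weil restriction of a homomorphism $H'\to H$. Then pullback on cohomology, at compatible levels, is equivariant for $\Gamma^{\rm pl}_{\mu'}\subset\Gamma^{\rm pl}_\mu$.*

Let $E_\tau\supset\tau(F)$ be the field of definition of $\mu_\tau$, and let $d_\tau$ be the dimension of its flag variety. The product $\prod_\tau W_{E_\tau}$ of Weil groups is a subgroup of $\Gamma^{\rm pl}_\mu$.

Let $\nu_\tau$ be the cocharacter of $G$ which is $\mu_\tau$ in position $\tau$ and trivial elsewhere. It has reflex field $E_\tau$, and gives a representation $r_\tau$ of $\widehat G\rtimes W_{E_\tau}$, normalized as in [DHKZ, §5.5]. For $a\in\Lambda[W_{E_\tau}]$, put
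$$P_{\tau,a}(X)=\det\big(X-(r_\tau\circ\phi^{\rm univ})(a)\big),$$
where $\phi^{\rm univ}$ is the universal L-parameter. The coefficients of this polynomial lie in the spectral Bernstein center. They act on cohomology through the Fargues–Scholze map to the Bernstein center of $G(\mathbb Q_p)$.

**Theorem 3.** *Suppose that $\ell\nmid|\pi_0(Z(G))|$. Let $W_{E_\tau}$ act on $R\Gamma(S_K,\mathbb W)$ or $R\Gamma_c(S_K,\mathbb W)$ through the $\tau$-th factor of the plectic group, Tate twisted by $(d_\tau/2)$. Then $P_{\tau,a}(a)=0$ for every $a\in\Lambda[W_{E_\tau}]$.*

**Corollary 4.** *Suppose in addition that $\Lambda$ is a field, and let $\phi$ be a semisimple L-parameter over $\overline{\mathbb F}_\ell$. Consider the localization at $\phi$ of $H^i(S_K,\mathbb W)\otimes\overline{\mathbb F}_\ell$ or of $H_c^i(S_K,\mathbb W)\otimes\overline{\mathbb F}_\ell$. Each of its irreducible subquotients under $\prod_\tau W_{E_\tau}$ occurs in*
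$$\boxtimes_{\tau\in I}\,(r_\tau\circ\phi|_{W_{E_\tau}})(-d_\tau/2).$$

### 1.3. Earlier work, and the limits of this paper

Li-Huerta proved the plectic conjecture for moduli of shtukas over function fields [LH1]. He then proved it for local Shimura varieties and deduced it for the basic locus [LH2]. The idea of regarding one leg for $G$ as several legs for $H$, and of obtaining the permutations from fusion, is taken from his work.

The passage from Hecke operators to the cohomology of the whole Shimura variety is due to [DHKZ]. For split p, their Theorem 4 is the Weil group form of Theorem 1 for $R\Gamma$, under the hypothesis $\ell\nmid|\pi_0(Z(G))|$. The argument for Corollary 4 follows [DHKZ1, Theorem 9.2.1]. Eichler–Shimura relations for partial Frobenius operators were obtained earlier by Lee [Le]. The paper [DHKZ] also announces work of Feng, Tamiozzo and Zhang on non-split primes. I have not seen that work, and I claim no priority over it.

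This paper falls short of the central problems in the subject. It does not prove the global plectic conjecture: nothing here relates the actions constructed at two different primes. It does not treat $\ell=p$, and it gives no new case of the compatibility of the Fargues–Scholze correspondence with endoscopy. It completes the local plectic result of [DHKZ], using the methods of that paper and of [LH2].

### 1.4. The proof

The cohomology of $S_K$ is the value of a Hecke operator on a sheaf on $\operatorname{Bun}_G$. A $G$-bundle on the Fargues–Fontaine curve of $\mathbb Q_p$ is an $H$-bundle on the curve of $F$. Thus one modification for $G$ consists of $|I|$ modifications for $H$, at conjugate points.

We let these points move independently. Where they are distinct, the kernel of the Hecke operator is a constant sheaf, which is visibly symmetric. Fusion extends the symmetry across the diagonals. The resulting complex is constant in the positions of the points, so its descent datum is an action of the plectic Weil group. Finiteness of the cohomology then lets us pass to the profinite group.

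### 1.5. Organization and notation

Section 2 contains two lemmas and the results that we quote. Section 3 constructs the plectic Hecke operator. Section 4 proves the results above.

Let $C$ be the completion of $\overline{\mathbb Q}_p$ and $k$ its residue field. All v-stacks are over $\operatorname{Spd}k$. We write $D(Z)=D_{\text{ét}}(Z,\Lambda)$, regarded as an ∞-category. For a locally profinite group $W$, we put $BW=[\operatorname{Spd}k/W]$, and we identify $D^+(BW)$ with the bounded below derived category of smooth representations of $W$.

For a finite extension $L/\mathbb Q_p$ in $C$, we put $\operatorname{Div}^1_L=\operatorname{Spd}C/W_L$. Here the Weil group acts over $k$ as in [FS, §IV.7].

## 2. Preliminaries

### 2.1. Plectic groups

An element of $\Gamma^{\rm pl}$ is a tuple $\gamma=(\gamma_\tau)\in\operatorname{Gal}_{\mathbb Q_p}^I$ such that $\sigma_\gamma\colon\tau\mapsto\gamma_\tau\circ\tau$ is a permutation of $I$. The product is given by
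$$(\gamma\gamma')_\tau=\gamma_{\sigma_{\gamma'}(\tau)}\gamma'_\tau.$$
The element $\gamma$ fixes $\mu$ if and only if $\gamma_\tau(\mu_\tau)=\mu_{\sigma_\gamma(\tau)}$ for all $\tau$. The subgroup $\operatorname{Gal}_E$ consists of the constant tuples fixing $\mu$.

Let $W^{\rm pl}_\mu\subset\Gamma^{\rm pl}_\mu$ consist of the tuples with all entries in $W_{\mathbb Q_p}$, topologized as a subset of $W_{\mathbb Q_p}^I$. Choose a finite Galois extension $L/\mathbb Q_p$ which splits $F$ and $G$. Then $W_L^I\subset W^{\rm pl}_\mu$ and $\operatorname{Gal}_L^I\subset\Gamma_\mu^{\rm pl}$ are open normal subgroups with the same finite quotient, which we call $Q$.

**Lemma 2.1.** *Restriction from $\Gamma^{\rm pl}_\mu$ to $W^{\rm pl}_\mu$ is an equivalence on bounded complexes of smooth representations with finite cohomology groups.*

*Proof.* The group $\Gamma_\mu^{\rm pl}$ is the completion of $W^{\rm pl}_\mu$ along its open subgroups of finite index, because this is true of $\operatorname{Gal}_L^I$ and $W_L^I$. So the two groups have the same finite smooth modules.

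They also have the same cohomology with coefficients in such a module. By the Hochschild–Serre spectral sequence for $Q$, it suffices to compare $\operatorname{Gal}_L^I$ with $W_L^I$. By the spectral sequence for their common inertia subgroup, it then suffices to compare $\widehat{\mathbb Z}^I$ with $\mathbb Z^I$. For a finite module, both of these cohomologies are computed by the same Koszul complex.

For complexes $M,N$ as in the statement, $R\operatorname{Hom}_\Lambda(M,N)$ is bounded below with finite cohomology groups. Taking its derived invariants under the two groups shows that restriction is fully faithful. The essential image is then closed under cones and contains all finite modules, so it contains every complex in question. ∎

### 2.2. Descent

Put $Y=(\operatorname{Spd}C)^I$. The following is a variant of [FS, Proposition IV.7.1].

**Lemma 2.2.** *Let a locally profinite group $W$ act continuously on $Y$, and let $Z$ be a small v-stack. Then pullback*
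$$D(Z\times BW)\longrightarrow D(Z\times[Y/W])$$
*is fully faithful. An object lies in its essential image if and only if its pullback to $Z\times Y$ comes from $D(Z)$. The same holds with $\operatorname{Spd}C$ in place of $Y$.*

*Proof.* For every small v-stack $Z'$, the functor $D(Z')\to D(Z'\times\operatorname{Spd}C)$ is fully faithful [Sc, Theorem 19.5]. By iteration, so is $D(Z')\to D(Z'\times Y)$.

By v-descent, the functor in the statement is the totalization of the functors
$$D(Z\times W^n)\to D(Z\times Y\times W^n).$$
Each is fully faithful, hence so is the totalization. An object of the target lies in its image exactly when each of its terms lies in the image of the corresponding functor. Every term is a pullback of the term with $n=0$, so it suffices to test that one. ∎

### 2.3. Quoted results

Let $X_S$ be the relative Fargues–Fontaine curve of $\mathbb Q_p$, and put $X_{S,F}=X_S\otimes_{\mathbb Q_p}F$. Then $G$-bundles on $X_S$ are the same as $H$-bundles on $X_{S,F}$; see [FS, §IX.6]. We use the following results.

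**(I1)** [DHKZ, Theorem 1 and §2.1] There is an Igusa stack $\bar\pi\colon\operatorname{Igs}_{K^p}\to\operatorname{Bun}_G$. Its pullback along the Beauville–Laszlo map $\operatorname{Gr}_{G,\mu^{-1}}\to\operatorname{Bun}_G$ is the Shimura variety of infinite level at p. This diagram is compatible with the action of $\mathsf G(\mathbb A_f^p)$ on the tower. By work of Kim [Ki], it is functorial in the Shimura datum.

**(I2)** [DHKZ, §5.3] Consider the correspondence
$$\operatorname{Bun}_G\xleftarrow{\ q_0\ }\big[\operatorname{Gr}_{G,\mu^{-1}}/(\varphi^{\mathbb Z}\times G(\mathbb Q_p))\big]\xrightarrow{\ h_0\ }BG(\mathbb Q_p)\times\operatorname{Div}^1_E,$$
where $\varphi$ is Frobenius. Put $A=R\bar\pi_*\mathbb W$ and $A_c=\bar\pi_!\mathbb W$. As complexes of representations of $G(\mathbb Q_p)\times W_E$, we have
$$Rh_{0*}q_0^*A\simeq\varinjlim_{K_p}R\Gamma(S_{K_pK^p},\mathbb W),\qquad Rh_{0*}q_0^*A_c\simeq\varinjlim_{K_p}R\Gamma_c(S_{K_pK^p},\mathbb W).$$
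If $K^p$ is acceptable with respect to $K_p$, the derived $K_p$-invariants are the corresponding complexes at level $K$.

**(S1)** [FS, §VI.9, especially Proposition VI.9.3] Over a power of $\operatorname{Div}^1$, the Satake category consists of the flat, universally locally acyclic, relatively perverse sheaves on the local Hecke stack. It contains the iterated convolution of objects placed at separate legs. Its restriction to the locus of pairwise disjoint legs is fully faithful. These assertions persist after a finite étale base change.

**(S2)** [FS, Corollary V.2.3] Pullback is an equivalence $D(\operatorname{Bun}_G)\simeq D(\operatorname{Bun}_G\times\operatorname{Spd}C)$.

**(S3)** [FS, Chapter X], [DHKZ, §§5.5–5.6] If $\ell\nmid|\pi_0(Z(G))|$, perfect complexes on the stack of L-parameters act on $D(\operatorname{Bun}_G)$. The vector bundle $r\circ\phi^{\rm univ}$ acts as the Hecke operator of $r$, compatibly with the Weil group actions. On the open stratum $i_1\colon BG(\mathbb Q_p)\hookrightarrow\operatorname{Bun}_G$, global functions act through the Bernstein center.

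## 3. The plectic Hecke operator

### 3.1. The legs

A point $x\colon S\to\operatorname{Spd}C$ determines a divisor $D_x\subset X_S$ of degree one. Each $\tau\in I$ determines a lift $D_{x,\tau}\subset X_{S,F}$ of $D_x$. The preimage of $D_x$ is the disjoint union of these lifts. We write the action of $W_{\mathbb Q_p}$ on $\operatorname{Spd}C$ on the left, so that
$$D_{\gamma x,\gamma\circ\tau}=D_{x,\tau}.\tag{3.1}$$

To a point $(x_\tau)$ of $Y$ we attach the divisors $D_\tau=D_{x_\tau,\tau}$, and we label $D_\tau$ by $\mu_\tau^{-1}$. Let $W_\mu^{\rm pl}$ act on $Y$ by
$$(\gamma x)_{\sigma_\gamma(\tau)}=\gamma_\tau x_\tau.$$
By (3.1) and the definition of $W^{\rm pl}_\mu$, this action permutes the labelled divisors. The subgroup $W_L^I$ fixes each of them. They are therefore defined over
$$Y_L=Y/W_L^I=(\operatorname{Div}^1_L)^I.$$
Note that $[Y_L/Q]=[Y/W^{\rm pl}_\mu]$. Let $U\subset Y_L$ be the open locus on which the $D_\tau$ are pairwise disjoint. It is stable under $Q$.

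Let $\mathcal H\to Y_L$ be the local Hecke stack of modifications of $H$-bundles along $\sum_\tau D_\tau$, bounded by the labels. Where divisors coincide, their bounds are added. Let $\operatorname{Gr}\to Y_L$ be the corresponding Schubert variety of modifications of the trivial bundle. It is proper over $Y_L$.

Neither space depends on an ordering of the labelled divisors. Hence $Q$ acts on both, and we have maps
$$\operatorname{Bun}_G\xleftarrow{\ q\ }[\operatorname{Gr}/(G(\mathbb Q_p)\times Q)]\xrightarrow{\ h\ }BG(\mathbb Q_p)\times[Y_L/Q].$$
The map $h$ is proper, and the middle term also maps to $[\mathcal H/Q]$.

### 3.2. The kernel

Choose an ordering of $I$. Let $m\colon\widetilde{\mathcal H}\to\mathcal H$ be the stack of successive modifications, of type $\mu_\tau^{-1}$ along $D_\tau$, performed in that order. The map $m$ is proper, and it is an isomorphism over $U$. Put
$$\mathcal S=Rm_*\Lambda.$$
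Thus $\mathcal S|_U=\Lambda$.

**Proposition 3.1.** *There is a unique $Q$-equivariant structure on $\mathcal S$ which restricts over $U$ to the tautological one on $\Lambda$. With this structure, $\mathcal S$ is canonically independent of the ordering. The uniqueness also holds for every subgroup of $Q$.*

*Proof.* Suppose first that $F$ is a field. Each $\mu_\tau$ is minuscule, so the constant sheaf on its Schubert cell, shifted by $d_\tau$, lies in the Satake category. The object $\mathcal S[d]$ is the convolution of these sheaves. It therefore lies in the Satake category by (S1). So does $g^*\mathcal S[d]$ for each $g\in Q$, since the conditions defining that category do not depend on the order of the legs.

By the full faithfulness in (S1), the tautological isomorphism $g^*\Lambda\simeq\Lambda$ over $U$ extends uniquely to $g^*\mathcal S\simeq\mathcal S$. The cocycle identity holds because it holds over $U$. The object $\mathcal S[d]$ lies in the heart of the relative perverse t-structure, so it has no negative self-extensions. Hence the cocycle identity is all that is needed for an equivariant structure in the ∞-categorical sense.

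The same full faithfulness gives the uniqueness assertions. It also extends the identity of $\Lambda|_U$ uniquely to an equivariant isomorphism between the sheaves attached to two orderings.

In general, $Y_L$, $U$, $\mathcal H$ and $Q$ are products over the field factors of $F$, and $\mathcal S$ is an exterior product. We take the exterior product of the structures just constructed. By the Künneth formula, a morphism between such exterior products is again determined by its restriction to $U$. This gives uniqueness. ∎

We now regard $\mathcal S$ as a complex on $[\mathcal H/Q]$. For $B\in D(\operatorname{Bun}_G)$, define
$$\mathcal T(B)=Rh_*(q^*B\otimes\mathcal S)\ \in\ D\big(BG(\mathbb Q_p)\times[Y/W_\mu^{\rm pl}]\big).$$
By uniqueness in Proposition 3.1, this does not depend on $L$.

### 3.3. The action of the plectic Weil group

Let $T_\tau$ be the operator whose kernel is the constant sheaf on the stack of modifications of type $\mu_\tau^{-1}$ along $D_{x,\tau}$. Such a modification of $H$-bundles is a modification of $G$-bundles of type $\nu_\tau^{-1}$ along $D_x$. Hence $T_\tau[d_\tau](d_\tau/2)$ is the Hecke operator of $G$ attached to $r_\tau$.

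**Proposition 3.2.** *Let $B\in D(\operatorname{Bun}_G)$.*

1. *The object $\mathcal T(B)$ lies in the full subcategory $D(BG(\mathbb Q_p)\times BW_\mu^{\rm pl})$.*
2. *Its restriction to the diagonal subgroup $W_E$ is $Rh_{0*}q_0^*B$, functorially in $B$.*
3. *For each $\tau$, there is $B_\tau\in D(\operatorname{Bun}_G)$ such that the restriction of $\mathcal T(B)$ to the factor $W_{E_\tau}$ is $i_1^*T_\tau(B_\tau)$.*

*Proof.* (1) By Lemma 2.2, it suffices to show that the pullback of $\mathcal T(B)$ to $BG(\mathbb Q_p)\times Y$ comes from $BG(\mathbb Q_p)$.

By proper base change and the projection formula for $m$, this pullback is obtained by applying the operators $T_\tau$ in succession and then applying $i_1^*$. Each $T_\tau$ uses its own copy of $\operatorname{Spd}C$. The first operator produces an object on $\operatorname{Bun}_G\times\operatorname{Spd}C$, which comes from $\operatorname{Bun}_G$ by (S2). The next operator commutes with pullback in the coordinates already introduced, by proper base change. So we may apply (S2) again, and the assertion follows by induction.

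(2) The diagonal $\operatorname{Spd}C\to Y$ is equivariant for $W_E\to W^{\rm pl}_\mu$. It induces
$$\Delta\colon\operatorname{Div}^1_E\to[Y/W^{\rm pl}_\mu],$$
lying over $BW_E\to BW^{\rm pl}_\mu$. Restriction to $W_E$ is therefore computed by $\Delta^*$.

At a diagonal point $x$, the divisors $D_{x,\tau}$ are disjoint, and their union is the preimage of $D_x$. This has two consequences. First, the pullback of our correspondence along $\Delta$ is the correspondence $(q_0,h_0)$ of (I2). Second, $\Delta$ factors through $[U/Q]$, where $\mathcal S$ is the constant sheaf with its tautological descent datum. Proper base change now gives (2). In particular, no sign character or Tate twist appears.

(3) Order $I$ so that $T_\tau$ is applied last. The subgroup $\prod_{\tau'}W_{E_{\tau'}}$ fixes every labelled divisor, so it acts on $\widetilde{\mathcal H}$. The resulting equivariant structure on $Rm_*\Lambda$ is tautological over $U$. By Proposition 3.1, it agrees with ours.

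Let $B_\tau$ be the object of $D(\operatorname{Bun}_G)$ obtained as in (1) by applying all the operators other than $T_\tau$. The factor $W_{E_\tau}$ acts only on the coordinate $x_\tau$, so it acts through its usual action on $i_1^*T_\tau(B_\tau)$. ∎

## 4. Cohomology of Shimura varieties

### 4.1. Proof of Theorem 1

Apply $\mathcal T$ to the complexes $A$ and $A_c$ of (I2). By Proposition 3.2(1), we obtain bounded below complexes of smooth representations of $G(\mathbb Q_p)\times W^{\rm pl}_\mu$. Set
$$M_K=R\Gamma(K_p,\mathcal T(A)),\qquad M_{K,c}=R\Gamma(K_p,\mathcal T(A_c)).$$
These are complexes of smooth representations of $W^{\rm pl}_\mu$. By Proposition 3.2(2) and (I2), their restrictions to $W_E$ are $R\Gamma(S_K,\mathbb W)$ and $R\Gamma_c(S_K,\mathbb W)$.

Since $S_K$ is an algebraic variety and $\Lambda$ is finite, both complexes are bounded with finite cohomology groups. By Lemma 2.1, they extend uniquely to complexes of representations of $\Gamma^{\rm pl}_\mu$. The proof of that lemma applies equally to $W_E\subset\operatorname{Gal}_E$. Hence the identifications over $W_E$ extend uniquely to identifications over $\operatorname{Gal}_E$.

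Changes of level and Hecke operators at p come from the action of $G(\mathbb Q_p)$, which commutes with $W^{\rm pl}_\mu$. Away from p, they come from maps between Igusa stacks over $\operatorname{Bun}_G$, by (I1). They therefore induce morphisms between the complexes $A$, or between the complexes $A_c$, to which we apply the functor $\mathcal T$. Full faithfulness in Lemma 2.1 makes all these morphisms equivariant for $\Gamma^{\rm pl}_\mu$. ∎

### 4.2. Proof of Theorem 2

Over $U$, the complex $M_K$ is the cohomology of a family. Define
$$f\colon\mathcal X_K=\big[(\operatorname{Igs}_{K^p}\times_{\operatorname{Bun}_G}\operatorname{Gr}|_U)/(K_p\times Q)\big]\longrightarrow[U/Q].$$

The map $[(\operatorname{Gr}|_U)/K_p]\to\operatorname{Bun}_G$ is cohomologically smooth. Indeed, its source is étale over the global Hecke stack restricted to $U$. That stack is a bundle of products of flag varieties over $\operatorname{Bun}_G\times U$, and $U$ is cohomologically smooth.

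Since $\mathcal S|_U=\Lambda$, smooth base change identifies $Rf_*\mathbb W$ with the pullback of $M_K$ to $[U/Q]$. Under this identification, the isomorphism of §4.1 is the base change map from $\Delta^*Rf_*\mathbb W$ to the cohomology of the fiber over $\Delta$. In particular, it respects cup products and pullbacks.

Finite representations of $W^{\rm pl}_\mu$ embed fully faithfully in local systems on $[Y_L/Q]$, by Lemma 2.2. Restriction of local systems to $[U/Q]$ is also fully faithful. This is the assertion $j_*\Lambda=\Lambda$, for the underived pushforward along $j\colon U\to Y_L$, which is the case of the trivial group in (S1). Consequently, any morphism between the cohomology sheaves of such families over $[U/Q]$ comes from a morphism of representations of $W^{\rm pl}_\mu$.

For (1), apply this to the relative cup product
$$R^if_*\mathbb W\otimes R^jf_*\mathbb W'\to R^{i+j}f_*(\mathbb W\otimes\mathbb W').$$
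Its pullback along $\Delta$ is the cup product of $S_K$, which is therefore $W^{\rm pl}_\mu$-equivariant.

For (2), take one field $L$ for both data, and let $Q'\subset Q$ be the finite quotient attached to $\mu'$. The homomorphism $H'\to H$ gives a map of Schubert varieties over $U$. Together with the map of Igusa stacks in (I1), it gives a morphism
$$\mathcal X'_{K'}\to\mathcal X_K\times_{[U/Q]}[U/Q']$$
over $[U/Q']$. Its fiber over the diagonal induces the given map of Shimura varieties. Pullback on relative cohomology is a morphism of local systems on $[U/Q']$, so pullback on the cohomology of the Shimura varieties is $W^{\rm pl}_{\mu'}$-equivariant.

In both cases, equivariance for the profinite group follows from density of the Weil group. ∎

### 4.3. Proof of Theorem 3

Let $B$ be $A$ or $A_c$. By Proposition 3.2(3) and (S3), there is a $W_{E_\tau}$-equivariant isomorphism
$$\mathcal T(B)[d_\tau](d_\tau/2)\simeq i_1^*(\mathcal V_\tau*B_\tau),\qquad\mathcal V_\tau=r_\tau\circ\phi^{\rm univ}.$$
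On the right, $a$ acts through an endomorphism of the vector bundle $\mathcal V_\tau$ whose characteristic polynomial is $P_{\tau,a}$. The Cayley–Hamilton theorem gives $P_{\tau,a}(a)=0$ on $\mathcal V_\tau$, and hence on $\mathcal V_\tau*B_\tau$.

After applying $i_1^*$, the coefficients act through the Bernstein center, by (S3). Taking derived $K_p$-invariants proves the theorem. ∎

### 4.4. Proof of Corollary 4

Let $M$ be the localization in question. It is finite dimensional over $\overline{\mathbb F}_\ell$. Fix $\tau$, and twist the action of $W_{E_\tau}$ on $M$ by $(d_\tau/2)$.

Let $J\subset\overline{\mathbb F}_\ell[W_{E_\tau}]$ be the annihilator of the semisimplification of $r_\tau\circ\phi$. For $a\in J$, the polynomial $P_{\tau,a}$ specializes at $\phi$ to $X^{\dim r_\tau}$. Its non-leading coefficients therefore act nilpotently on $M$, and they commute with $a$. Theorem 3, applied over a finite field containing the coefficients of $a$, shows that $a$ acts nilpotently on $M$.

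The image of $J$ is thus a nil ideal of the finite dimensional algebra generated by $W_{E_\tau}$ in $\operatorname{End}(M)$. It kills every simple subquotient of $M$. The simple modules of $\overline{\mathbb F}_\ell[W_{E_\tau}]/J$ are exactly the constituents of $r_\tau\circ\phi$. So every simple $W_{E_\tau}$-subquotient of $M$ is such a constituent.

Finally, a finite dimensional irreducible representation of $\prod_\tau W_{E_\tau}$ over $\overline{\mathbb F}_\ell$ is an exterior product of irreducible representations of the factors. Applying the preceding paragraph to each $\tau$ and undoing the twists gives the corollary. ∎
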